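\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{bbm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{abcthm}{Theorem}
\renewcommand{\theabcthm}{\Alph{abcthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\tl}{\mathrm{TL}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\frakS}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\Csp}{\mathrm{Csp}}
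\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}

\begin{document}

\title[Temperley-Lieb algebras and Thom spectra]{Temperley-Lieb algebras, the James construction, and Thom spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper identifies the spaces behind the homology of the Temperley-Lieb algebras.
We show that the classifying space of the monoid of planar diagrams on $n$ strands is the stage $J_{\lfloor n/3\rfloor}(S^2)$ of the James construction. In the limit it is $\Omega S^3$, which gives a planar analogue of the Barratt-Priddy-Quillen theorem.
We then show that, over any commutative ring spectrum and for any parameter, the reduced homology of the Temperley-Lieb algebra on $2n$ strands is a suspension of a Thom spectrum over $\Omega J_n(S^2)$.
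Over the sphere spectrum, with parameter $-p$, these Thom spectra include the spectra $y(k)$ of Mahowald, Ravenel and Shick, they converge to $H\bF_p$, and they are $K(h)$-acyclic exactly when $n\geq p^h$.
Finally we prove homological stability for the Brauer monoids, with optimal slope, and compute their rational homology in all degrees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A homological stability theorem usually comes with a space.
The symmetric groups have the stable homology of a component of $QS^0$~\cite{BarrattPriddy}, the braid groups have that of $\Omega^2S^3$~\cite{Segal}, and mapping class groups have that of an infinite loop space built from cobordisms~\cite{GMTW}.
In each case the space explains the homology groups and connects them with the rest of homotopy theory.

Boyd and Hepworth~\cite{BHStability} brought the methods of homological stability to the \emph{Temperley-Lieb algebras}.
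Their tool was the complex of planar injective words, whose combinatorics they studied in~\cite{BHComb}.
The high connectivity of this complex forces the homology of the algebra to vanish in a range, and beyond that range the homology is controlled by the top homology of the complex, the \emph{Fineberg module}.
They regarded the Temperley-Lieb and Brauer algebras as algebras of one-dimensional cobordisms. In the introduction of~\cite{BHStability} they asked whether stability for algebras of cobordisms has a geometric explanation, and whether it can be approached through $E_k$-algebras.

In this paper we find the spaces that belong to the one-dimensional case.
They are the stages of the James construction on $S^2$, and they account for the homology in every degree.
They also show that the Temperley-Lieb algebras, taken over the sphere spectrum, produce some familiar objects of chromatic homotopy theory.

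\subsection{Temperley-Lieb algebras and diagram monoids}
Let $R$ be a commutative ring and let $a\in R$.
A basis of the Temperley-Lieb algebra $\tl_n(R,a)$ consists of the ways to pair off $n$ dots on the left and $n$ dots on the right by disjoint arcs in a strip.
Two diagrams are multiplied by joining them, each closed loop being traded for a factor of~$a$.
The \emph{trivial module} $\one$ is a copy of $R$ killed by all non-identity diagrams, and the \emph{homology} of the algebra is $\Tor_*^{\tl_n(R,a)}(\one,\one)$.

If closed loops are simply erased, the diagrams form a finite monoid $\cT_n$, the \emph{Jones monoid} or \emph{Temperley-Lieb monoid}.
Allowing unpaired dots gives the \emph{Motzkin monoid} $\cM_n$, and allowing arcs to cross instead gives the \emph{Brauer monoid} $\cB_n$.
Adding a horizontal strand embeds each monoid in the next, and we write $\cT_\infty$, $\cM_\infty$ and $\cB_\infty$ for the unions.
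The homology of the classifying space of a monoid is $\Tor$ over the monoid ring for the module on which \emph{every} element acts as~$1$. It is therefore a different invariant from the homology just defined, but we will see that the two are closely related.

\subsection{Results}
The \emph{James construction} $J_\infty$ is the free topological monoid on the based space $S^2$. It is homotopy equivalent to $\Omega S^3$.
The words of length at most $k$ form a subcomplex $J_k=J_k(S^2)$, with one cell in each of the dimensions $0,2,\ldots,2k$.

\begin{abcthm}\label{theorem-james}
There are homotopy equivalences $B\cT_\infty\simeq\Omega S^3\simeq B\cM_\infty$ and, for every $n\geq0$,
\[
B\cT_n\simeq J_{\lfloor n/3\rfloor}(S^2),\qquad B\cM_n\simeq J_{\lfloor n/2\rfloor}(S^2).
\]
The maps $B\cT_n\to B\cT_\infty$ and $B\cM_n\to B\cM_\infty$ correspond to the inclusions into $J_\infty$.
\end{abcthm}

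In particular the Jones monoids satisfy homological and homotopical stability with slope exactly $2/3$. No plus construction is needed to identify the limit.

We now return to the algebras and their trivial modules.
In Section~\ref{section-spectra} we define $\tl_n(R,a)$ and $\one$ for any $E_\infty$-ring spectrum $R$ and any $a\in\pi_0R$. The homology is then the $R$-module $\one\otimes_{\tl_n(R,a)}\one$, whose homotopy groups are the $\Tor$ groups above when $R$ is an ordinary ring.
Put $R'=R[(1+a)^{-1}]$. The unit $1+a$ determines a double loop map $\Omega^2S^3\to BGL_1(R')$, and for $1\leq n\leq\infty$ we write $Y_n(R,a)$ for the Thom spectrum of the composite
\[
\Omega J_n\longrightarrow\Omega^2S^3\longrightarrow BGL_1(R').
\]

\begin{abcthm}\label{theorem-thom}
Let $R$ be an $E_\infty$-ring spectrum, let $a\in\pi_0R$, and let $n\geq1$. Then $\one\otimes_{\tl_{2n-1}(R,a)}\one\simeq R$, and
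\[
\one\otimes_{\tl_{2n}(R,a)}\one\ \simeq\ R\oplus\Sigma^{2n-1}Y_n(R,a).
\]
In particular, if $R$ is an ordinary commutative ring and $d>0$, then
\[
\Tor_d^{\tl_{2n}(R,a)}(\one,\one)\cong H_{d-2n+1}(\Omega J_n(S^2);R'),
\]
where the generator of $\pi_1\Omega J_n(S^2)\cong\Z$ acts on $R'$ by $1+a$.
\end{abcthm}

The link between the two theorems is that, when $a=0$, the reduced homology of the Temperley-Lieb algebra on $2n$ strands is a shift of the homology of the \emph{loop space} of $B\cM_{2n}$.

Theorem~\ref{theorem-thom} has its strongest consequences over the sphere spectrum $\bS$. Fix a prime $p$ and take $a=-p$. (For $p=2$ this is the parameter that arises in the invariant theory of $SL_2$.)
Let $K(h)$ denote Morava $K$-theory of height $h$ at $p$, and let $y(k)$ denote the spectrum used by Mahowald, Ravenel and Shick~\cite{MRS} in their work on the telescope conjecture.

\begin{abcthm}\label{theorem-sphere}
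For $n\geq1$, let $\widetilde H(2n)$ be the cofibre of the unit $\bS\to\one\otimes_{\tl_{2n}(\bS,-p)}\one$.
\begin{enumerate}
\item There is a $2n$-connected map $\Sigma^{1-2n}\widetilde H(2n)\to H\bF_p$.
\item If $n=p^k-1$, then $\Sigma^{1-2n}\widetilde H(2n)\simeq y(k)$.
\item For $h\geq1$, we have $K(h)_*\widetilde H(2n)=0$ if and only if $n\geq p^h$.
\end{enumerate}
\end{abcthm}

The first part is a secondary stability theorem whose stable object is an Eilenberg-Mac\,Lane spectrum. The third part says that at each chromatic height the reduced homology disappears in all degrees at once, when the number of strands reaches $2p^h$.

Our last result applies the method of Theorem~\ref{theorem-james} to diagrams that need not be planar. Write $|\mu|$ for the size of a partition $\mu$, and $\ell(\mu)$ for its number of parts.

\begin{abcthm}\label{theorem-brauer}
The map $B\cB_n\to B\cB_\infty$ is $(2\lfloor n/3\rfloor+1)$-connected. If $n\geq5$ and $n\equiv2\pmod 3$, it is not $(2\lfloor n/3\rfloor+2)$-connected. For every $n$,
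\[
\sum_d\dim H_d(B\cB_n;\Q)\,q^d=\sum_\mu q^{2|\mu|},
\]
where $\mu$ ranges over the partitions into distinct parts with $2|\mu|+\ell(\mu)\leq n$.
\end{abcthm}

The Brauer diagrams form the reduced unoriented cobordism category in dimension one, whose classifying space is $\Omega^{\infty-2}MTO(2)$ by work of Steinebrunner~\cite[Section~5]{Steinebrunner}. By Lemma~\ref{lemma-monoid}, $B\cB_\infty$ is a component of that space. So Theorem~\ref{theorem-brauer} shows that the spaces $\Omega^2B\cB_n$ approximate, in an explicit range, the space $\Omega^\infty MTO(2)$ that carries the stable homology of mapping class groups of non-orientable surfaces~\cite{GMTW,Wahl}.

\subsection{Earlier work}
For ordinary rings, the odd case of Theorem~\ref{theorem-thom} is due to Sroka~\cite{Sroka}.
The closest precursor of the even case is the work of Boyd, Boyde, Randal-Williams and Sroka~\cite{BBRS}.
They showed that over an ordinary ring the homology is a shift of that of a \emph{dga of planar loops}, and they gave a small model for this dga, which for $a=0$ is the cobar construction of an explicit coalgebra.
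Our Proposition~\ref{proposition-reduction} extends their reduction to ring spectra. Their model is what suggested looking for the James construction, and the last formula of Theorem~\ref{theorem-thom} should be seen as a topological form of their answer.
The new content here is the identification of the spaces and spectra. Our proofs do not use the results of~\cite{BBRS}.

The monoid $\cT_3$ is the five-element monoid that Fiedorowicz~\cite{Fiedorowicz} showed to have classifying space $S^2$, which is the first non-trivial case of Theorem~\ref{theorem-james}.
The resolution in Section~\ref{section-tiles} is of the kind introduced by Sroka~\cite{Sroka} and Boyde~\cite{Boyde}.
Stability for the Brauer algebras with the module $\one$ was proved in~\cite{BHP}; Theorem~\ref{theorem-brauer} concerns the constant module, for which the stable homology is quite different.

\subsection{Outline}
Section~\ref{section-background} collects the homotopy theory we need, and Section~\ref{section-diagrams} introduces the three diagram categories.
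Section~\ref{section-tiles} computes the effect on homology of raising the number of dots, and Section~\ref{section-james} uses this to prove Theorem~\ref{theorem-james}.
Section~\ref{section-spectra} constructs Temperley-Lieb algebras over ring spectra.
Theorems~\ref{theorem-thom}, \ref{theorem-sphere} and~\ref{theorem-brauer} are proved in Sections~\ref{section-thom}, \ref{section-sphere} and~\ref{section-brauer} respectively.

\section{Background on loop spaces and Thom spectra}\label{section-background}

In this section we state the results from homotopy theory that we rely on, and prove two short lemmas. Only the first two paragraphs are needed for Theorems~\ref{theorem-james} and~\ref{theorem-brauer}. A map of spaces or spectra is \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. Chains and homology have integer coefficients unless we say otherwise.

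James~\cite{James} showed that $J_\infty\simeq\Omega S^3$, compatibly with the multiplications. The Pontryagin ring $H_*(J_\infty)$ is polynomial on the fundamental class of $S^2$, and $J_k$ is the $2k$-skeleton of $J_\infty$.

For ring spectra we work in the setting of~\cite{LurieHA}, and we identify an ordinary ring with its Eilenberg-Mac\,Lane spectrum. The Thom spectrum $Y_n(R,a)$ is an $E_1$-$R$-algebra, and $Y_\infty(R,a)$ is an $E_2$-$R$-algebra. These commute with base change in $R$, and $Y_n(\Z,0)=C_*(\Omega J_n)$.

\begin{thm}[{\cite[Theorems 3.5, 4.10 and 5.1]{ACB}}]\label{theorem-acb}
Suppose that $1+a$ is a unit in $\pi_0R$.
\begin{enumerate}
\item For an $E_1$-$R$-algebra $A$, let $BGL_1(R)_{\downarrow A}$ be the $E_1$-space of free $R$-modules of rank one equipped with a map to $A$. Algebra maps $Y_n(R,a)\to A$ correspond, naturally in $A$, to $E_1$-lifts of $\Omega J_n\to BGL_1(R)$ to $BGL_1(R)_{\downarrow A}$.
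\item $Y_\infty(R,a)$ is the free $E_2$-$R$-algebra with a nullhomotopy of $a$. Thus it maps to every $E_2$-$R$-algebra in whose $\pi_0$ the element $a$ vanishes, and $C_*(\Omega^2S^3)$ is the free $E_2$-$\Z$-algebra on a class of degree~$1$.
\item $Y_\infty(\bS_p,-p)\simeq H\bF_p$, where $\bS_p$ is the $p$-complete sphere.
\end{enumerate}
\end{thm}

The third part is due to Mahowald~\cite{Mahowald} for $p=2$ and to Hopkins for odd~$p$.

\begin{lemma}\label{lemma-lift}
Suppose that $1+a$ is a unit and that $1\leq n<\infty$. If $A\to A'$ is a $2n$-connected map of $E_1$-$R$-algebras, then every algebra map $Y_n(R,a)\to A'$ lifts to $A$.
\end{lemma}

\begin{proof}
Let $X_A$ be the unit component of $BGL_1(R)_{\downarrow A}$. It is a connected $E_1$-space and hence a loop space. As $\Omega J_n$ is connected, Theorem~\ref{theorem-acb}(1) reduces us to lifting a based map $J_n\to BX_{A'}$ to $BX_A$.
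The map $BGL_1(R)_{\downarrow A}\to BGL_1(R)_{\downarrow A'}$ lies over $BGL_1(R)$ and is $\Omega^\infty A\to\Omega^\infty A'$ on fibres. So $BX_A\to BX_{A'}$ is $(2n+1)$-connected, and the lift exists because $J_n$ has dimension $2n$.
\end{proof}

\begin{lemma}\label{lemma-bar}
Let $A\to A'$ be a map of connective $E_1$-$\Z$-algebras, both with $H_0=\Z$. If $\Z\otimes_A\Z\to\Z\otimes_{A'}\Z$ is an equivalence, then so is $A\to A'$.
\end{lemma}

\begin{proof}
Over such an algebra, tensoring with $\Z$ preserves the lowest homology group of a bounded below module, so it detects equivalences between such modules. Applying this over $A'$ shows that $\Z\otimes_AA'\to\Z$ is an equivalence. Applying it over $A$ then gives the claim.
\end{proof}

Finally, let $\cC$ be a compactly generated $R$-linear stable $\infty$-category. We write $\hom$ for its mapping $R$-modules, and $\langle e_1,e_2,\ldots\rangle$ for the localising subcategory generated by the objects $e_i$. If $e$ is compact, then the colocalisation of $W$ onto $\langle e\rangle$ is $\hom(e,W)\otimes_{\End(e)}e$. So for compact $V$ there is a cofibre sequence
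\begin{equation}\label{equation-verdier}
\hom(e,W)\otimes_{\End(e)}\hom(V,e)\longrightarrow\hom(V,W)\longrightarrow\hom_{\cC/\langle e\rangle}(V,W).
\end{equation}

\section{Diagram categories}\label{section-diagrams}

The monoids are easier to study once the number of dots is allowed to vary. In this section we introduce the resulting categories and compare them with the monoids.

\subsection{Definitions}
A \emph{diagram} from $m$ to $n$ is a partition of $m$ left dots and $n$ right dots into blocks of size one or two. Blocks of size two are drawn as arcs in the strip between the two columns of dots, and the diagram is \emph{planar} if the arcs can be made disjoint. A \emph{right block} is a block consisting only of right dots. To form $g\circ f$ we paste the right dots of $f$ to the left dots of $g$, and we put two outer dots in the same block when a path connects them.

\begin{defn}[The diagram categories]
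The categories $\cT$, $\cM$ and $\cB$ have objects $0,1,2,\ldots$. The morphisms of $\cM$ are the planar diagrams, those of $\cB$ are the diagrams in which all blocks have size two, and $\cT=\cM\cap\cB$. Stacking diagrams gives each a strict monoidal structure $\otimes$, which is addition on objects.
\end{defn}

From now on $\cD$ is any one of the three, so that $\cD_n=\End_\cD(n)$. Let $\cD_{\leq n}$ be the full subcategory on the objects $j\leq n$, where we also require $j\equiv n\pmod2$ if $\cD$ is $\cT$ or $\cB$. Let $\cD_{<n}$ be obtained from it by removing the object~$n$. Let $G_n$ be the group of units of $\cD_n$. This is the symmetric group $\frakS_n$ for $\cB$, and is trivial for $\cT$ and $\cM$.

\begin{defn}[Tiles]
A \emph{tile} is a subset of $\{1,\ldots,n\}$ of the following form:
\[
\{i,i+1\}\ \text{ for }\cT,\qquad\{i\}\text{ or }\{i,i+1\}\ \text{ for }\cM,\qquad\{i,j\}\text{ with }i\neq j\ \text{ for }\cB.
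\]
Let $P_n$ be the poset of sets of pairwise disjoint tiles, ordered by reverse inclusion, and let $P_n^\circ=P_n\setminus\{\emptyset\}$. For $\sigma\in P_n$, let $n_\sigma$ be the number of dots not covered by~$\sigma$. Let $i_\sigma\colon n_\sigma\to n$ be the diagram whose right blocks are the tiles of $\sigma$, and which joins the other right dots to the left dots in order. For $f\colon j\to n$, let $\sigma(f)\in P_n$ be the set of tiles that are right blocks of~$f$.
\end{defn}

\begin{lemma}\label{lemma-tiles}
Let $f\colon j\to n$ be a morphism of $\cD$.
\begin{enumerate}
\item Each $i_\sigma$ has a left inverse, and $f$ factors through $i_\sigma$ if and only if $\sigma\subseteq\sigma(f)$.
\item If $j\leq n$, then $\sigma(f)=\emptyset$ if and only if $j=n$ and $f\in G_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mirror image of $i_\sigma$ is a left inverse. Right blocks persist under precomposition, and if $\sigma\subseteq\sigma(f)$ then deleting the tiles of $\sigma$ from $f$ gives a factorisation. This proves~(1).
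If $f$ has a right block, then one of its right blocks is a tile: any will do for $\cB$, and an innermost one will do in the planar cases. If $f$ has no right block, then every right dot is joined to a left dot, which for $j\leq n$ makes $f$ a permutation. This proves~(2).
\end{proof}

\subsection{Comparison with the monoids}

\begin{lemma}\label{lemma-monoid}
The inclusion $B\cD_n\to B\cD_{\leq n}$ is a homotopy equivalence of simply connected spaces. It identifies $B\cD_n\to B\cD_\infty$, up to homotopy, with the inclusion of $B\cD_{\leq n}$ into the component of $B\cD$ that contains it.
\end{lemma}

\begin{proof}
Every object $j$ of $\cD_{\leq n}$ is a retract of $n$, by Lemma~\ref{lemma-tiles}(1). So the comma category $\cD_n/j$ is a retract of $\cD_n/n$, which has a terminal object, and Quillen's Theorem~A~\cite{Quillen} shows that the inclusion is an equivalence.

The group $\pi_1B\cD_n$ is the group completion of $\cD_n$. The smallest object of $\cD_{\leq n}$ has no endomorphism but the identity, so the corresponding idempotent $e\in\cD_n$ satisfies $efe=e$ for all $f$. Hence the group completion is trivial.

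Adding two strands extends to the functor $-\otimes2\colon\cD_{\leq n}\to\cD_{\leq n+2}$. Tensoring with the arc $0\to2$ is a natural transformation from the inclusion to this functor. Comparing the two mapping telescopes along $n,n+2,n+4,\ldots$ gives the last claim.
\end{proof}

\section{The complex of tiles}\label{section-tiles}

We now compute the homology of the pair $(B\cD_{\leq n},B\cD_{<n})$. The answer is expressed through a simplicial complex, which takes over the role that planar injective words play in~\cite{BHStability,BHComb}.

\begin{defn}[The complex of tiles]
Let $\Delta_n$ be the simplicial complex whose simplices are the elements of $P_n^\circ$. Let $K_n$ be its augmented chain complex, graded so that $\sigma\in P_n$ has degree $|\sigma|$. Thus $H_r(K_n)=\widetilde H_{r-1}(\Delta_n)$. Stacking sets of tiles defines products $K_m\otimes K_n\to K_{m+n}$.
\end{defn}

\begin{prop}\label{proposition-layers}
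There are isomorphisms
\[
H_*(B\cD_{\leq n},B\cD_{<n})\cong H_*(G_n;K_n\otimes K_n),
\]
where the right side is hyperhomology for the diagonal action. For $\cT$ and $\cM$, the products on the left induced by $\otimes\colon\cD_{\leq m}\times\cD_{\leq n}\to\cD_{\leq m+n}$ correspond, up to sign, to the products in the two tensor factors on the right.
\end{prop}

\begin{proof}
Write $\cA=\cD_{\leq n}$, $\cA'=\cD_{<n}$ and $G=G_n$. Left and right $\cA$-modules will mean covariant and contravariant functors from $\cA$ to abelian groups. Taking chains on the nerves of comma categories, define complexes of left modules and of right modules by
\begin{align*}
F(j)&=C_*(\cA/j),&F'(j)&=C_*(\cA'/j),&\bar F&=F/F',\\
E(j)&=C_*(j/\cA),&E'(j)&=C_*(j/\cA'),&\bar E&=E/E'.
\end{align*}
In each degree these are sums of representable modules, and for $F'$ and $E'$ the representing objects lie in $\cA'$. If $j\in\cA'$ then all four comma categories are contractible, so $\bar F(j)$ and $\bar E(j)$ are acyclic.

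We first identify $\bar F(n)$. By Lemma~\ref{lemma-tiles}, the rule $f\mapsto\sigma(f)$ defines $G$-equivariant functors $\cA/n\to P_n$ and $\cA'/n\to P_n^\circ$, each with right adjoint $\sigma\mapsto i_\sigma$. So $\bar F(n)\simeq C_*(BP_n,BP_n^\circ)$. The pair $(BP_n,BP_n^\circ)$ has one relative cell for each $\sigma\in P_n$, namely the $|\sigma|$-dimensional cube formed by the subsets of $\sigma$, and its cellular chain complex is $K_n$. Thus $\bar F(n)\simeq K_n$ equivariantly. By reflection, $\bar E(n)\simeq K_n$ too.

Now consider the maps
\begin{equation}\label{equation-zigzag}
\bar E(n)\otimes^{\mathbb L}_{\Z G}\bar F(n)\longrightarrow\bar E\otimes_\cA\bar F\longleftarrow E\otimes_\cA\bar F\longrightarrow\Z\otimes_\cA\bar F=C_*(B\cA,B\cA').
\end{equation}
The third is a quasi-isomorphism because $E$ resolves the constant module $\Z$. The second is one because its kernel $E'\otimes_\cA\bar F$ is built from the acyclic complexes $\bar F(j)$ with $j\in\cA'$.

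For the first map we prove more: if $M$ is any bounded below complex of right modules that is acyclic on $\cA'$, then $M(n)\otimes^{\mathbb L}_{\Z G}\bar F(n)\to M\otimes_\cA\bar F$ is a quasi-isomorphism. By truncation we may assume that $M$ is a single module vanishing on $\cA'$. Non-invertible endomorphisms of $n$ factor through $\cA'$, so such a module is just a $\Z G$-module. Taking a free resolution, we may assume that $M(n)=\Z G$. This $M$ has a resolution
\[
\cdots\longrightarrow\bigoplus_{|\sigma|=2}\Z\cA(-,n_\sigma)\longrightarrow\bigoplus_{|\sigma|=1}\Z\cA(-,n_\sigma)\longrightarrow\Z\cA(-,n),
\]
with the simplicial differential. Indeed, by Lemma~\ref{lemma-tiles} its value at $j$ is the sum, over all $f\colon j\to n$, of the augmented chain complex of the simplex with vertex set $\sigma(f)$, and this is acyclic unless $f\in G$. Every term with $\sigma\neq\emptyset$ becomes acyclic after tensoring with $\bar F$. So $M\otimes_\cA\bar F\simeq\bar F(n)$, as required.

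It remains to consider products, in the cases where $G$ is trivial. The functor $\otimes$ sends $\cD_{<m}\times\cD_{\leq n}$ and $\cD_{\leq m}\times\cD_{<n}$ into $\cD_{<m+n}$. Together with the Eilenberg-Zilber map it therefore induces products on the complexes $\bar F$, $E$ and $\bar E$, and the three maps of~\eqref{equation-zigzag} respect these. Finally, $\sigma(f\otimes g)$ is obtained by stacking $\sigma(f)$ and $\sigma(g)$, and the stacking map $P_m\times P_n\to P_{m+n}$ takes a product of two cubes isomorphically onto a cube. So the products on $\bar F(n)$ and $\bar E(n)$ correspond to the product on $K_n$.
\end{proof}

\section{Planar diagrams and the James construction}\label{section-james}

In this section we compute the homology of the complex of tiles in the two planar cases, and deduce Theorem~\ref{theorem-james}. Set
\begin{align*}
w&=3,& z&=\{2,3\}-\{1,2\}\in K_3&&\text{for }\cT,\\
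w&=2,& z&=\{1,2\}-\{1\}\in K_2&&\text{for }\cM.
\end{align*}
In both cases $z$ is a difference of two tiles, and so is a cycle of degree~$1$.

\begin{lemma}\label{lemma-spheres}
For $\cT$, the homology of $K_n$ is a single $\Z$ in degree $k$ if $n=3k$ or $n=3k+1$, and is zero if $n=3k+2$. For $\cM$, it is a single $\Z$ in degree $k$ if $n=2k$, and is zero if $n$ is odd. In both cases $z^k$ generates $H_k(K_{wk})$.
\end{lemma}

\begin{proof}
Let $n\geq w$. For $\cT$, the simplices that avoid the tile $\{2,3\}$ form a cone with apex $\{1,2\}$. For $\cM$, the simplices that avoid the tile $\{1,2\}$ form a cone with apex $\{1\}$. In either case we obtain an acyclic subcomplex of $K_n$, and the quotient is $K_{n-w}$ shifted up by one degree. Multiplication by $z$ is a section of the quotient map, so it is a quasi-isomorphism. The lemma follows by induction from the cases $n<w$, in which $\Delta_n$ is empty or a point.
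\end{proof}

The space $B\cD$ is a topological monoid. Write $B_0\cD$ for its unit component. This is all of $B\cM$, and is the part of $B\cT$ spanned by the even objects.

\begin{prop}\label{proposition-james}
Let $\cD$ be $\cT$ or $\cM$, and put $k=\lfloor n/w\rfloor$.
\begin{enumerate}
\item The homology of $B\cD_{\leq n}$ is $\Z$ in degrees $0,2,\ldots,2k$ and zero otherwise. In degrees at most $2k$ it maps isomorphically to the homology of the corresponding component of $B\cD$.
\item There is a map of topological monoids $J_\infty\to B_0\cD$ that is a homotopy equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{proposition-layers} and Lemma~\ref{lemma-spheres}, the pair $(B\cT_{\leq j},B\cT_{<j})$ has homology $\Z$ in degree $2i$ if $j$ is $3i$ or $3i+1$, and has no other homology. Exactly one of $3i$ and $3i+1$ has the parity of $n$, and it is at most $n$ precisely when $i\leq k$. For $\cM$, the only contributions are a $\Z$ in degree $2i$ when $j=2i$. All of these lie in even degrees, so the long exact sequences of the pairs break up, and (1) follows.

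Let $x$ generate $H_2(B\cD_{\leq w})$. Its image in $H_2(B\cD_{\leq w},B\cD_{<w})$ is $\pm z\otimes z$. By the multiplicativity in Proposition~\ref{proposition-layers}, the power $x^i$ maps to the generator $\pm z^i\otimes z^i$ of $H_{2i}(B\cD_{\leq wi},B\cD_{<wi})$. So $x^i$ generates $H_{2i}$ of its component of $B\cD$.

For $\cM$ this says that $H_*(B\cM)=\Z[x]$. For $\cT$, let $u\in H_0(B\cT)$ be the class of the object $1$, so that $u^2=1$. Then $ux$ and $xu$ both generate $H_2(B_0\cT)$, and hence agree up to sign. Therefore $(xu)^i=\pm x^iu^i$ generates $H_{2i}(B_0\cT)$, and $H_*(B_0\cT)=\Z[xu]$.

The space $B_0\cD$ is simply connected by Lemma~\ref{lemma-monoid}, so the polynomial generator is represented by a based map $S^2\to B_0\cD$. This extends to a map of monoids $J_\infty\to B_0\cD$. The extension is a homology isomorphism between simply connected CW complexes, which proves~(2).
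\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-james}]
Lemma~\ref{lemma-monoid} with $n=0$ and Proposition~\ref{proposition-james}(2) give $B\cD_\infty\simeq B_0\cD\simeq J_\infty$. By the same lemma and Proposition~\ref{proposition-james}(1), the space $B\cD_n$ is simply connected, its homology is free and lies in degrees at most $2k$, and $B\cD_n\to B\cD_\infty\simeq J_\infty$ is an isomorphism on homology in those degrees. The first two properties imply that $B\cD_n$ has the homotopy type of a CW complex of dimension $2k$. So the map deforms into $J_k$. The resulting map $B\cD_n\to J_k$ is a homology isomorphism, and hence a homotopy equivalence.
\end{proof}

\section{Temperley-Lieb algebras over ring spectra}\label{section-spectra}

Throughout this section $R$ is an $E_\infty$-ring spectrum and $a\in\pi_0R$. We construct the Temperley-Lieb algebras and their trivial modules, and reduce their homology to a single ring spectrum.

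\subsection{Definitions}
To replace loops by factors of $a$ in a coherent way, one must remember the set of loops that a composition creates, rather than just their number. Cospans do this for us.

Let $\Csp$ be the $(2,1)$-category of cospans of finite sets, symmetric monoidal under disjoint union. Let $\Par$ be the ordinary category of finite sets in which a morphism from $X$ to $X'$ is a partition of $X\sqcup X'$. Sending a cospan $X\to W\leftarrow X'$ to the partition by non-empty fibres is a symmetric monoidal functor $\Csp\to\Par$. Let $\Csp_\emptyset$ be the full subcategory of $\Csp$ on the empty set, whose endomorphisms form the groupoid $\Fin$ of finite sets and bijections. Its image in $\Par$ is the trivial category. So if $\Csp_\emptyset$ acts trivially on $\cT$ and $\Par$, the pullback
\[
\cK=\cT\times_\Par\Csp
\]
is an associative algebra in $\infty$-categories with an action of $\Csp_\emptyset$. A morphism of $\cK$ is a planar diagram together with a finite set of loops, and composition adds the newly closed loops to that set. In particular $\cK(m,n)\simeq\cT(m,n)\times\Fin$.

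Passing to presheaves of spectra is symmetric monoidal~\cite[Section~4.8]{LurieHA}. It turns $\Csp_\emptyset$ into the category of modules over $\bS\{t\}=\Sigma^\infty_+\Fin$, the free $E_\infty$-ring on a class $t$ of degree~$0$. Let $\bS\{t\}\to R$ send $t$ to $a$.

\begin{defn}[The Temperley-Lieb algebra $\tl_n(R,a)$]
Let
\[
\cC=\cC(R,a)=\Fun(\cK^{\mathrm{op}},\mathrm{Sp})\otimes_{\Mod_{\bS\{t\}}}\Mod_R,
\]
and let $[n]\in\cC$ be the object represented by $n$. We define $\tl_n(R,a)=\End_\cC([n])$.
\end{defn}

Thus $\cC$ is a presentably monoidal $R$-linear stable $\infty$-category. It is compactly generated by the $[n]$, we have $[m]\otimes[n]=[m+n]$, and $\hom([m],[n])$ is the free $R$-module on $\cT(m,n)$. When $R$ is an ordinary ring these modules are discrete, and the $[n]$ span the usual Temperley-Lieb category with parameter~$a$.

\subsection{The trivial module}
Fix $m$. Composing with $i_\sigma$ never closes a loop, so $\sigma\mapsto[m_\sigma]$ is a functor $P_m\to\cC$. Extend it by zero to a cube indexed by all sets of tiles, and let $V_m$ be the total cofibre. This object receives a map from $[m]$, and it has a finite filtration with one quotient $\Sigma^{|\sigma|}[m_\sigma]$ for each $\sigma\in P_m$.

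By Lemma~\ref{lemma-tiles}(1), applying $\hom([j],-)$ to the cube gives a sum of cubes indexed by the diagrams $f\colon j\to m$. The summand for $f$ is constant with value $R$ on the subsets of $\sigma(f)$ and is zero elsewhere, so its total cofibre vanishes unless $\sigma(f)=\emptyset$. Hence
\begin{equation}\label{equation-standard}
\hom([j],V_m)=0\quad\text{for }j<m,\qquad\hom([m],V_m)\simeq R.
\end{equation}
Using mirror images and the total fibre, we obtain in the same way a compact object $V^m\to[m]$. It has filtration quotients $\Sigma^{-|\sigma|}[m_\sigma]$, and $\hom(V^m,[j])=0$ for $j<m$.

In the quotient $\cC/\langle[0],\ldots,[m-1]\rangle$ the maps $V^m\to[m]\to V_m$ become equivalences. By the vanishing just noted, the endomorphisms of $[m]$ in this quotient can be computed either as $\hom([m],V_m)$ or as $\hom(V^m,[m])$, and by~\eqref{equation-standard} they form the algebra~$R$.

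\begin{defn}[The trivial module $\one$]
The quotient functor gives an algebra map $\tl_m(R,a)\to R$, and $\one$ denotes $R$ with the resulting action. So $\one\simeq\hom([m],V_m)$ as a right module and $\one\simeq\hom(V^m,[m])$ as a left module.
\end{defn}

Every non-identity diagram factors through a smaller object and so acts as zero. For an ordinary ring this is therefore the usual trivial module.

\subsection{Planar loops}
For $j\geq1$, a zigzag exhibits $[j]$ as a retract of $[j+2]$ without closing any loop. So $\langle[m]\rangle$ contains every $[j]$ with $1\leq j\leq m$ and $j\equiv m\pmod2$.

\begin{defn}[The ring spectrum of planar loops]
For $1\leq n\leq\infty$, let $L_n=L_n(R,a)$ be the endomorphism algebra of $[0]$ in $\cC/\langle[j]:1\leq j\leq2n\rangle$.
\end{defn}

The odd objects have no maps to or from the even ones, so for finite $n$ it is enough to divide by $\langle[2n]\rangle$. Then~\eqref{equation-verdier} gives a cofibre sequence
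\[
\hom([2n],[0])\otimes_{\tl_{2n}(R,a)}\hom([0],[2n])\longrightarrow R\longrightarrow L_n,
\]
and $L_\infty$ is the colimit of the $L_n$. So the $L_n$ commute with base change in $R$. A composite of diagrams $0\to2n\to0$ closes at least one loop, and can close exactly one. It follows that $a=0$ in $\pi_0L_n$, and that if $R$ is connective then $L_n$ is connective with $\pi_0L_n=\pi_0R/(a)$.

The subcategory $\langle[j]:j\geq1\rangle$ is a two-sided tensor ideal, so the quotient by it is again monoidal and $R$-linear, with unit $[0]$. Hence $L_\infty$ is an $E_2$-$R$-algebra.

\begin{prop}\label{proposition-reduction}
If $m$ is odd then $\one\otimes_{\tl_m(R,a)}\one\simeq R$. If $m=2n\geq2$ then $\one\otimes_{\tl_m(R,a)}\one\simeq R\oplus\Sigma^{2n-1}L_n$.
\end{prop}

\begin{proof}
Taking $e=[m]$ in~\eqref{equation-verdier} gives a cofibre sequence
\[
\one\otimes_{\tl_m(R,a)}\one\longrightarrow\hom(V^m,V_m)\longrightarrow\hom_{\cC/\langle[m]\rangle}(V^m,V_m).
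\]
By~\eqref{equation-standard} the middle term is $R$, generated by the composite $V^m\to[m]\to V_m$. So the first map is split by the unit. In $\cC/\langle[m]\rangle$ the object $[m_\sigma]$ vanishes unless $\sigma$ covers every dot. If $m$ is odd there is no such $\sigma$, and the third term is zero. If $m=2n$ there is exactly one, and it has $n$ tiles. Then $V_m\simeq\Sigma^n[0]$ and $V^m\simeq\Sigma^{-n}[0]$ in the quotient, and the third term is $\Sigma^{2n}L_n$.
\end{proof}

\section{Planar loops and Thom spectra}\label{section-thom}

In this section we identify $L_n$ with $Y_n$. We treat $(R,a)=(\Z,0)$ first, using the Motzkin category, and then show that this case controls the universal one.

\begin{prop}\label{proposition-motzkin}
There are equivalences of $E_1$-$\Z$-algebras $L_n(\Z,0)\simeq C_*(\Omega B\cM_{\leq2n})$ for $1\leq n\leq\infty$, compatible as $n$ varies. For $n=\infty$ this is an equivalence of $E_2$-$\Z$-algebras.
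\end{prop}

The proof uses a known relation between Motzkin and Temperley-Lieb diagrams; compare~\cite{BenkartHalverson,DotyGiaquinto}.

\begin{proof}
The finite sums of the objects $[j]$ span an ordinary additive monoidal subcategory of $\cC=\cC(\Z,0)$. We define a monoidal functor $\rho$ from $\cM$ to this subcategory. On objects, put
\[
\rho(m)=([0]\oplus[1])^{\otimes m}=\bigoplus_{X\subseteq\{1,\ldots,m\}}[\,|X|\,].
\]
A diagram $g\in\cM(m,m')$ amounts to a set $X$ of left dots, a set $X'$ of right dots, and a morphism $|X|\to|X'|$ of $\cT$ formed by its arcs. So it determines a map $\bar g\colon\rho(m)\to\rho(m')$ with a single non-zero matrix entry, and the $\bar g$ form a basis of $\hom(\rho(m),\rho(m'))$. Put $\rho(f)=\sum\bar g$, where $g$ ranges over the diagrams obtained from $f$ by erasing some set of arcs.

This respects identities and $\otimes$. To see that it respects composition, expand $\rho(f')\rho(f)$. A term vanishes unless the arcs kept in $f$ and in $f'$ use the same middle dots. The other terms correspond to sets of components of the pasted diagram, each of which is a closed loop or a path between two outer dots. Those that involve a loop vanish because $a=0$, and the rest add up to $\rho(f'\circ f)$.

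The $\rho(f)$ are unitriangular in the basis $\bar g$, so $\rho$ is fully faithful on the linearisation of $\cM$. The objects $\rho(0),\ldots,\rho(2n)$ are compact and generate $\langle[0],\ldots,[2n]\rangle$. Hence $\rho$ extends to an equivalence
\[
\Fun(\cM_{\leq2n}^{\mathrm{op}},\Mod_\Z)\simeq\langle[0],\ldots,[2n]\rangle.
\]
We claim that killing $[1],\ldots,[2n]$ on the right is the same as inverting all morphisms of $\cM_{\leq2n}$ on the left. Once these objects are killed, each $\rho(f)$ becomes the identity of $[0]$. Conversely, the diagram $0\to m$ with no arcs is sent to the inclusion of the summand $[0]$, so inverting it kills $[1],\ldots,[m]$. This proves the claim.

The localisation is therefore the category of local systems of $\Z$-module spectra on $B\cM_{\leq2n}$, and $[0]$ becomes the free local system on the base point. Its endomorphism algebra is $C_*(\Omega B\cM_{\leq2n})$. These identifications are all induced by $\rho$, so they are compatible. For $n=\infty$, the monoidal functor $\cM\to\cC/\langle[j]:j\geq1\rangle$ inverts every morphism and so factors through a monoidal functor from the $\infty$-groupoid $B\cM$. Our equivalence is the map that this induces on endomorphisms of the unit, and hence is an $E_2$-map.
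\end{proof}

\begin{thm}\label{theorem-loops}
For every $R$ and $a$ there is an equivalence of $E_2$-$R$-algebras $Y_\infty(R,a)\simeq L_\infty(R,a)$. For each finite $n\geq1$ it lifts to an equivalence of $E_1$-$R$-algebras $Y_n(R,a)\simeq L_n(R,a)$.
\end{thm}

\begin{proof}
Both sides commute with base change, and inverting $1+a$ does not alter $L_n$ because $a=0$ in $\pi_0L_n$. So we may assume that $R=\bS\{t\}[(1+t)^{-1}]$ and $a=t$. This ring is connective, and $\Lambda=\pi_0R$ is $\Z[t,(1+t)^{-1}]$. Every $L_n$ is connective with $\pi_0=\Lambda/(t)=\Z$. The same holds for $Y_n$, since $\pi_0Y_n$ is the module of coinvariants for the action of $1+t$ on $\Lambda$.

Write $\bar A=A\otimes_R\Z$, where $t$ maps to $0$. We will use the following observation.
\begin{itemize}
\item[$(*)$] An $R$-module map $A\to A'$ between any two of the $Y_n$ and $L_n$ is $k$-connected if $\bar A\to\bar A'$ is.
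\end{itemize}
Indeed, $t^2$ annihilates the homotopy groups of the cofibre $Q$. So if $\pi$ is its lowest non-zero homotopy group, then $\pi/t\pi$ is non-zero, and it is the lowest homology group of $\bar Q$.

\emph{Step 1: the case $n=\infty$.}
Theorem~\ref{theorem-acb}(2) provides an $E_2$-map $\varphi\colon Y_\infty\to L_\infty$. We have $\bar Y_\infty=C_*(\Omega^2S^3)$. By Propositions~\ref{proposition-motzkin} and~\ref{proposition-james}(2), $\bar L_\infty$ is equivalent to this as an $E_2$-algebra. So the source and target of $\bar\varphi$ are both free on a class of degree $1$, and $\bar\varphi$ is an equivalence provided that it is an isomorphism on $H_1\cong\Z$.

Let $A$ be $Y_\infty$ or $L_\infty$. The cofibre sequence $A\otimes_R\Lambda\xrightarrow{\,t\,}A\otimes_R\Lambda\to\bar A$ gives a natural map $H_1(\bar A)\to\pi_0A$, which is surjective because $t$ annihilates $\pi_0A$. Both groups are infinite cyclic, so it is an isomorphism. As $\varphi$ is unital, it is an isomorphism on $\pi_0=\Z$. Thus $\bar\varphi$ is an isomorphism on $H_1$, and $\varphi$ is an equivalence by~$(*)$.

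\emph{Step 2: lifting.}
The inclusion $B\cM_{\leq2n}\to B\cM$ is $(2n+1)$-connected by Theorem~\ref{theorem-james}. So $\bar L_n\to\bar L_\infty$ is $2n$-connected by Proposition~\ref{proposition-motzkin}, and by~$(*)$ so is $L_n\to L_\infty$. Lemma~\ref{lemma-lift} now lifts the composite $Y_n\to Y_\infty\to L_\infty$ to an algebra map $\psi\colon Y_n\to L_n$.

\emph{Step 3: the lift is an equivalence.}
For a connected based space $X$ we have $\Z\otimes_{C_*(\Omega X)}\Z\simeq C_*(X)$, naturally in $X$. So $\bar\psi$ and $\bar\varphi$ induce the rows of a commutative square
\[
\begin{array}{ccc}
H_*(J_n)&\longrightarrow&H_*(B\cM_{\leq2n})\\
\downarrow&&\downarrow\\
H_*(J_\infty)&\longrightarrow&H_*(B\cM).
\end{array}
\]
The bottom map is an isomorphism by Step~1. Each vertical map is the inclusion of the part in degrees at most $2n$, by Proposition~\ref{proposition-james}(1). So the top map is an isomorphism. Then $\bar\psi$ is an equivalence by Lemma~\ref{lemma-bar}, and $\psi$ is an equivalence by~$(*)$.
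\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-thom}]
Combine Proposition~\ref{proposition-reduction} with Theorem~\ref{theorem-loops}. When $R$ is an ordinary ring, a map to $BGL_1(R')$ is a local system of rank one, and the homotopy groups of its Thom spectrum are the homology groups with those local coefficients.
\end{proof}

\begin{remark}[Dependence on the parameter]
Let $R$ be an ordinary ring. The loop space $\Omega J_n$ splits as $S^1\times X_n$, where $X_n$ is its universal cover, and our local system is pulled back from $S^1$. So for $d>0$ there is an isomorphism of abelian groups
\[
\Tor_d^{\tl_{2n}(R,a)}(\one,\one)\cong H_{d-2n+1}(X_n;R/a)\oplus H_{d-2n}(X_n;R_a),
\]
where $R_a$ is the annihilator of $a$. Since $X_1\simeq\Omega S^3$, two strands give $R/a$ in odd degrees and $R_a$ in positive even degrees, in agreement with the direct calculation in~\cite{BHStability}.
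\end{remark}

\begin{remark}[The Fineberg module]
Suppose in addition that $a=v+v^{-1}$ for a unit $v$, and let $\mathcal F_{2n}$ be the Fineberg module of~\cite{BHComb}. By~\cite{BHStability} we have $\Tor_j(\one,\mathcal F_{2n})\cong\Tor_{j+2n}(\one,\one)$ for $j\geq1$. So Theorem~\ref{theorem-thom} identifies this group with $H_{j+1}(\Omega J_n;R')$.
\end{remark}

\section{The sphere spectrum and Morava \texorpdfstring{$K$}{K}-theory}\label{section-sphere}

We now fix a prime $p$ and prove Theorem~\ref{theorem-sphere}. The spectrum $y(k)$ is by definition the Thom spectrum $Y_{p^k-1}(\bS_p,-p)$; see~\cite[Section~3]{MRS}. For $h\geq1$ let $k(h)$ be connective Morava $K$-theory, so that $\pi_*k(h)=\bF_p[v_h]$ with $v_h$ in degree $2p^h-2$, and $K(h)=k(h)[v_h^{-1}]$. We use two standard facts: the spectrum $K(h)$, and hence $k(h)$, admits an $E_1$-structure~\cite{Angeltveit}; and the Hurewicz image of $v_h$ in $H_*(k(h);\bF_p)$ is zero.

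\begin{proof}[Proof of Theorem~\ref{theorem-sphere}]
Write $L_n=L_n(\bS,-p)$, so that $\Sigma^{1-2n}\widetilde H(2n)\simeq L_n$ by Proposition~\ref{proposition-reduction}. Multiplication by $p$ is invertible on the cofibre of $\bS\to\bS_p$, so tensoring with $\bS_p$ does not change a ring spectrum in which $p=0$. We may therefore regard $L_n$ and $k(h)$ as $\bS_p$-algebras, and Theorem~\ref{theorem-loops} gives $L_n\simeq Y_n(\bS_p,-p)$. This proves~(2).

The map $\Omega J_n\to\Omega^2S^3$ is $2n$-connected, and hence so is the induced map of Thom spectra. By Theorem~\ref{theorem-acb}(3) we obtain a $2n$-connected algebra map $L_n\to H\bF_p$. This proves~(1).

For~(3), suppose first that $n\geq p^h$. Then $k(h)_*L_n\to k(h)_*H\bF_p$ is an isomorphism in degree $2p^h-2<2n$. The element $v_h\cdot1$ vanishes in the target, so it vanishes in the source. Thus $1=0$ in the ring $K(h)_*L_n$.

Now suppose that $n\leq p^h-1$. The truncation $k(h)\to H\bF_p$ is a $(2p^h-2)$-connected algebra map, so it is $2n$-connected. By Lemma~\ref{lemma-lift} there is an algebra map $L_n\to k(h)$. The composite $K(h)\otimes L_n\to K(h)\otimes k(h)\to K(h)$ splits the unit, and so $K(h)_*L_n\neq0$.
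\end{proof}

\section{Brauer monoids and matching complexes}\label{section-brauer}

In this section $\cD=\cB$, and so $\Delta_m$ is the \emph{matching complex} of the complete graph on $m$ vertices. We need three facts about it, which we state in terms of $K_m$. They are surveyed in~\cite{ShareshianWachs}.

\begin{thm}[{\cite{BLVZ,Bouc}}]\label{theorem-matching}
\leavevmode
\begin{enumerate}
\item $H_r(K_m)=0$ for $r<\lfloor(m+1)/3\rfloor$.
\item $H_k(K_{3k+1})\cong\Z/3$ for $k\geq2$.
\item $H_r(K_m)\otimes\Q$ is the sum of the Specht modules $S^\lambda$, one for each self-conjugate partition $\lambda$ of $m$ with $m-2r$ boxes on its main diagonal.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{theorem-brauer}]
By Lemma~\ref{lemma-monoid} we may replace $B\cB_n\to B\cB_\infty$ by the inclusion of $B\cB_{\leq n}$ into the union of the $B\cB_{\leq m}$ for $m=n+2,n+4,\ldots$. By Proposition~\ref{proposition-layers} and Theorem~\ref{theorem-matching}(1), the pair $(B\cB_{\leq m},B\cB_{<m})$ has no homology below degree $2\lfloor(m+1)/3\rfloor$, which is at least $2\lfloor n/3\rfloor+2$. All the spaces are simply connected, so the connectivity statement follows from the relative Hurewicz theorem.

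Now let $n=3k-1$ with $k\geq2$. For $m=3k+1$, the homology of the pair in degree $2k$ is the group of $\frakS_m$-coinvariants of $\Z/3\otimes\Z/3$. Any automorphism of $\Z/3$ is $\pm1$, so the diagonal action is trivial and this group is $\Z/3$. The later pairs have no homology below degree $2k+2$. Hence $H_{2k}(B\cB_\infty,B\cB_n)\cong\Z/3$, where $2k=2\lfloor n/3\rfloor+2$. This proves sharpness.

The rational Specht modules are self-dual and absolutely irreducible. So Proposition~\ref{proposition-layers} and Theorem~\ref{theorem-matching}(3) show that $H_*(B\cB_{\leq m},B\cB_{<m};\Q)$ has one basis element for each self-conjugate $\lambda\vdash m$. It lies in degree $m-\delta$, where $\delta$ is the number of diagonal boxes of $\lambda$. These degrees are even. Thus $H_*(B\cB_n;\Q)$ is the sum of these groups over all $m\leq n$ with $m\equiv n\pmod2$.

A self-conjugate $\lambda$ is determined by the arm lengths of its diagonal boxes, which can be any $\delta$ distinct non-negative integers. Let $\mu$ be the partition formed by the positive ones. Then $\delta$ is $\ell(\mu)$ or $\ell(\mu)+1$, we have $m=2|\mu|+\delta$, and the basis element lies in degree $2|\mu|$. For each $\mu$ with distinct parts, exactly one choice of $\delta$ gives $m\equiv n\pmod2$, and for that choice $m\leq n$ if and only if $2|\mu|+\ell(\mu)\leq n$. This gives the stated formula.
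\end{proof}

\end{document}
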